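\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\tn}[1]{\llbracket #1\rrbracket}
\newcommand{\lo}[1]{|\!|\!| #1|\!|\!|}
\newcommand{\eps}{\varepsilon}
\newcommand{\bT}{\mathbb T}
\newcommand{\bP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fs}{\mathfrak s}
\newcommand{\pp}{\mathsf p}
\newcommand{\dd}{\mathsf d}
\newcommand{\Mn}{M^\natural}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
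\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title{Water waves with viscosity on the damping time scale:\\ the range of validity of the Dias--Dyachenko--Zakharov system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We follow periodic gravity waves on a deep two-dimensional fluid of small viscosity $\nu$ over the time $1/\nu$ in which they decay. For analytic irrotational data of amplitude $\eps\le\kappa\sqrt\nu$, with $\kappa$ arbitrary, we solve the free boundary Navier--Stokes equations on this time scale and compute the solution up to a relative error $O(\nu^{1/4})$. Each mode decays at Lamb's rate. The momentum it loses drives the shear current predicted by Longuet-Higgins, and the current shifts the phases of the waves. We also solve the damped potential flow model of Dias, Dyachenko \& Zakharov for the same data. The model approximates the Navier--Stokes equations when $\eps^2\ll\nu$. When $\eps^2\sim\nu$, where damping and nonlinearity balance, its relative error does not tend to zero unless opposite wavenumbers carry equal energy.
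\end{abstract}

{\small\tableofcontents}

\section{Introduction}
Waves on water lose their energy slowly, over a great number of periods. In units where gravity, density and the fundamental wavenumber equal one, a two-dimensional periodic wave on deep water obeys
\begin{equation}\label{NS}\tag{NS}
\left\{\begin{aligned}
&u_t+u\cdot\nabla u+\nabla p+e_2=\nu\Delta u,\quad \dv u=0&&\text{in }\Omega(t)=\{x\in\bT,\ y<h(t,x)\},\\
&(pI-2\nu Su)\,n=0,\quad h_t=u\cdot(-h_x,1)&&\text{on }\Gamma(t)=\{y=h(t,x)\}.
\end{aligned}\right.
\end{equation}
Here $Su$ is the symmetric gradient, $n$ is the outer normal, $h$ has zero mean and $0<\nu\ll1$. We decompose $u=\nabla\Phi+u^{\rm r}$, with $\Phi$ harmonic and $u^{\rm r}$ tangent to $\Gamma(t)$, and we call $\xi$ the trace of $\Phi$, modulo constants. If $\nu=0$ and $u^{\rm r}=0$, then
\begin{equation}\label{WW}
h_t=G(h)\xi,\qquad \xi_t=-h-\frac{\xi_x^2}2+\frac{(G(h)\xi+h_x\xi_x)^2}{2(1+h_x^2)},
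\end{equation}
where $G(h)$ is the Dirichlet--Neumann operator.

Lamb \cite{La} found that a linear wave of wavenumber $k$ decays like $e^{-2\nu k^2t}$. Several models add this damping to \eqref{WW} while keeping the flow potential (see \cite{RFF,EABK}). That of Dias, Dyachenko \& Zakharov \cite{DDZ} reads
\begin{equation}\label{DDZ}\tag{DDZ}
\left\{\begin{aligned}
&\Delta\Phi=0&&\text{in }\Omega(t),\\
&\Phi_t+\tfrac12|\nabla\Phi|^2+h=-2\nu\Phi_{yy},\quad h_t=\nabla\Phi\cdot(-h_x,1)+2\nu h_{xx}&&\text{on }\Gamma(t).
\end{aligned}\right.
\end{equation}
Its viscous terms come from the linearization of \eqref{NS}. It is used, however, for nonlinear waves, in particular when the amplitude $\eps$ satisfies $\eps^2\sim\nu$, so that damping and cubic interactions act on the same time scale.

The rigorous work on \eqref{DDZ} concerns its Cauchy problem. Ambrose, Bona \& Nicholls \cite{ABN} treated a truncation, and Ngom \& Nicholls \cite{NN} the system with surface tension. Without surface tension, Granero-Belinch\'on \& Scrobogna \cite{GS} proved local existence for small data, and global existence for small data when $2\nu>2$. For the free boundary Navier--Stokes equations there are local and global results at fixed viscosity (for instance Beale \cite{Be} and Guo \& Tice \cite{GT}, in finite depth), with constants depending on $\nu$. The inviscid limits of Masmoudi \& Rousset \cite{MR} and Wang \& Xin \cite{WX} hold for times of order one, during which the damping is negligible. None of these results tells whether \eqref{DDZ} describes \eqref{NS} while a wave actually decays. We answer this question.

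On the formal side, Longuet-Higgins \cite{LH53,LH69} predicted that the surface boundary layer passes the momentum of a decaying wave to a mean current of size $\eps^2$; see also Liu \& Davis \cite{LD} and Weber \cite{We}. A current changes the phase speed \cite{SJ}, and coupled equations for waves and viscous mean flows have been derived by formal expansions \cite{VKM,Ga}. This mechanism is therefore not new. To our knowledge it had not been derived rigorously from \eqref{NS}.

Let $\Lambda=|\partial_x|$, let $f_k$ be the Fourier coefficients of $f=\sum f_ke^{ikx}$, and let $|f|_r$ be its $H^r(\bT)$ norm. We describe the wave by
$$a=h+i\Lambda^{1/2}\xi .$$
The initial velocity is irrotational, and the zero mean data satisfy
\begin{equation}\label{data}
\sum_k e^{\lambda|k|}\big(|(h_0)_k|+|(\xi_0)_k|\big)\le\eps\le\kappa\sqrt\nu .
\end{equation}
We put $a^0=a(0)$ and define the damped profile
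\begin{align}
\fa_k(t)&=a^0_k\exp\Big(-2\nu k^2t-i|k|^{1/2}t-i\int_0^t\omega_k\big(e^{-2\nu t'\Lambda^2}a^0\big)dt'\Big),\label{prof}\\
\omega_k(a)&=k\sum_l\sgn(l)\,|l|^{1/2}\min(|k|,|l|)\,|a_l|^2-\tfrac12|k|^{5/2}|a_k|^2.\label{omega}
\end{align}
The $\omega_k$ are the nonlinear frequency corrections of the inviscid problem. The current $\cU(t,y)$, $y<0$, is the decaying solution of
\begin{equation}\label{current}
\cU_t=\nu\,\cU_{yy},\qquad \cU_y(t,0)=2\sum_k\sgn(k)|k|^{5/2}|a^0_k|^2e^{-4\nu k^2t},\qquad \cU(0,y)=0.
\end{equation}
It produces the Doppler shifts
\begin{equation}\label{Theta}
\sigma_k(t)=2k|k|\int_{-\infty}^0\cU(t,y)e^{2|k|y}dy,\qquad \Theta_k(t)=\int_0^t\sigma_k\,dt',\qquad \fa^\Theta_k=e^{-i\Theta_k}\fa_k .
\end{equation}
Our main result concerns the Navier--Stokes equations.

\begin{theorem}\label{thm1}
Let $\lambda,\kappa,T,r>0$. There are $\nu_0,C>0$ such that, for $0<\nu\le\nu_0$ and data satisfying \eqref{data}, the problem \eqref{NS} has a solution on $[0,T/\nu]$. It is analytic in the tangential direction, it is unique in the class of Lemma \ref{local}, and for $0\le t\le T/\nu$
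$$
|a(t)-\fa^\Theta(t)|_r\le C\eps\nu^{1/4},\qquad \big\|u^{\rm r}(t)-\cU\big(t,y-h(t,x)\big)e_1\big\|_{L^2(\Omega(t))}\le C\eps\nu^{3/4}.
$$
\end{theorem}

The second result is its counterpart for the model. It covers the small viscosities that are excluded from the global theorem of \cite{GS}.

\begin{theorem}\label{thm2}
Under the same hypotheses \eqref{DDZ} has a global solution, and its amplitude $a^{\rm DDZ}=h+i\Lambda^{1/2}\xi$ satisfies
$$|a^{\rm DDZ}(t)-\fa(t)|_r\le C\eps\nu^{1/2}\qquad\text{for }0\le t\le T/\nu .$$
\end{theorem}

\begin{cor}\label{cor}
Let $a$ and $a^{\rm DDZ}$ be the solutions of \eqref{NS} and \eqref{DDZ} with the same data.
\begin{enumerate}
\item On $[0,T/\nu]$ we have $|a-a^{\rm DDZ}|_r\le C\eps\,(\eps^2/\nu+\nu^{1/4})$.
\item Let $a^0=\eps b$, with $b$ fixed and $\eps=\kappa\sqrt\nu$. Then $\eps^{-1}\sup_{[0,T/\nu]}|a-a^{\rm DDZ}|_0$ has a limit as $\nu\to0$. This limit vanishes if and only if $|b_k|=|b_{-k}|$ for every $k$.
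\end{enumerate}
\end{cor}

Thus \eqref{DDZ} gives the right energy spectrum throughout the range \eqref{data}, but for progressive waves it gives the right surface only when $\eps^2\ll\nu$. The multiplier $e^{-i\Theta_k}$ repairs it. For example, if $h_0=\eps\cos x$ and $\xi_0=\eps\sin x$, the Navier--Stokes surface is
$$
h=\eps e^{-2\nu t}\cos\Big(x-t-\frac{\eps^2}{\nu}\Big[\frac{1-e^{-4\nu t}}8+\theta(\nu t)\Big]\Big)+O(\eps\nu^{1/4}),
$$
where $\theta>0$ has Laplace transform $4p^{-3/2}(p+4)^{-1}(\sqrt p+2)^{-1}$. The model keeps the first term in the bracket, which is the Stokes correction, and omits the second, which grows like $\sqrt{\nu t/\pi}$. If $\eps^2\theta(T)=\pi\nu$, then at time $T/\nu$ it puts the crests where the fluid has its troughs.

The results are limited to two dimensions, a fixed period and analytic data. We do not claim that the rates are optimal, nor that the solution of \eqref{NS} is global.

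Let us describe the proof of Theorem \ref{thm1}. A direct energy estimate allows the growth $e^{C\eps t}$, which reaches $e^{C/\sqrt\nu}$. Viscosity alone does not prevent this. Without surface tension the $k$-th mode of the interface relaxes at a rate comparable to
\begin{equation}\label{beta}
\beta_k=\frac{\nu k^2}{1+\nu^2|k|^3},
\end{equation}
and $\beta_k\ll\sqrt\nu$ both at low and at very high frequencies.

We first flatten the domain by a map that follows the orbital motion of the particles, so that the velocity relative to the grid is $O(\nu)$ instead of $O(\eps)$. This is in the spirit of Wu's coordinates \cite{Wu} and of the Lagrangian mean of Andrews \& McIntyre \cite{AM}. In these coordinates the stress in \eqref{current} comes out of an exact identity. We then compute the wave, the boundary layer and the current, losing a fixed number of derivatives. This controls the frequencies below a small negative power of $\nu$. The higher frequencies are estimated without loss. For them we use a good unknown in the sense of Alinhac \cite{Al}, a normal form \cite{Sh} acting on both the potential and the vortical modes, and a radius of analyticity that depends on the solution, as in Chemin \cite{Ch}.

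\subsection{Notation}
We set $\delta=\sqrt\nu$ and $\tau=\nu t$, so that $\eps\le\kappa\delta$ and $\tau\le T$. The reference domain is $\Omega=\bT\times(-\infty,0)$, with boundary $\Gamma$. We write $B^\perp=(-B_2,B_1)$, $B\times V=B^\perp\cdot V$ and $\curl v=\partial_xv_2-\partial_yv_1$. In estimates $k$ stands for $\langle k\rangle=\max(1,|k|)$.

For a Fourier coefficient $f_k(y)$, the norms $\|f_k\|_0$ and $\|f_k\|_\infty$ are those of $L^2_y$ and $L^\infty_y$. We put $\|f_k\|_1=\|\partial_yf_k\|_0+\langle k\rangle\|f_k\|_0$, with dual norm $\|\cdot\|_{-1}$, and
$$\|f\|_{r,j}^2=\sum_k\langle k\rangle^{2r}\|f_k\|_j^2,\qquad j\in\{-1,0,1,\infty\}.$$
We often use $\|f_k\|_\infty\lesssim\|f_k\|_0^{1/2}\|f_k\|_1^{1/2}\lesssim k^{-1/2}\|f_k\|_1$.

The orthogonal projection of $L^2(\Omega)$ onto divergence free fields is $P$, and $Q=I-P$. The projection onto those that are also tangent to $\Gamma$ is $\bP$. For a zero mean function $\psi(x)$ and a field $f$ we put
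$$\cE\psi=\nabla e^{y\Lambda}\Lambda^{-1}\psi,\qquad \cT f=(Pf)_2|_\Gamma .$$
The properties of these operators and the product rule are collected in Appendix \ref{appA}. Constants never depend on $\nu$ or $\eps$, and $\nu$ is always small enough.

\section{The Arbitrary Lagrangian--Eulerian formulation}
\subsection{A family of diffeomorphisms}
Given a small zero mean function $\eta(t,x)$, we define
$$
X=\mathrm{id}+Y,\qquad Y=\cE\eta+c\,e^ye_2,\qquad c=\frac1{2\pi}\int_\bT\eta\Lambda\eta\,dx .
$$
Then $X$ maps $\Omega$ onto $\{y<h\}$, where $h(X_1)=X_2$ on $\Gamma$. There $\partial_xX_1=1-\Lambda\eta$, so the choice of $c$ is equivalent to $\int h\,dx=0$. Conversely, $h_0$ determines $\eta_0$ through the equation $\eta_0=h_0(x+\partial_x\Lambda^{-1}\eta_0)$ modulo constants. By \eqref{data} this is a contraction in the Wiener algebra with weight $e^{\lambda|k|/2}$, in which $\eta_0$ and $\xi_0\circ X_1$ are $O(\eps)$.

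The field $Y$ is a gradient, so $M=\nabla Y$ is symmetric. Let $\Mn$ be the adjugate of $M$ and $J=\det(I+M)$. Then $\Mn$ is linear in $M$, $J-1$ is at least quadratic in $\eta$, and
\begin{equation}\label{piola}
J(I+M)^{-1}=I+\Mn,\qquad \dv(\Mn f)=\Mn:\nabla f,\qquad (\Mn f)_2=-\eta_xf_1-(\Lambda\eta)f_2\ \text{ on }\Gamma .
\end{equation}

\subsection{The problem in the fixed domain}
We understand \eqref{NS} in the variational sense: for divergence free $\Psi\in H^1(\Omega(t))$,
\begin{equation}\label{weak}
\int_{\Omega(t)}(u_t+u\cdot\nabla u)\cdot\Psi+2\nu\int_{\Omega(t)}Su:S\Psi+\int_{\Gamma(t)}h\,\Psi\cdot n=0 .
\end{equation}
We set
$$U=u\circ X,\qquad D=U-Y_t,\qquad B=(I+M)^{-1}D,\qquad \Psi\circ X=J^{-1}(I+M)V,$$
and $\fs_M(U,V)=2\int_{\Omega(t)}Su:S\Psi$. The problem becomes
\begin{align}
&\dv\big((I+\Mn)U\big)=0,\label{div}\\
&\int_\Omega(U_t+B\cdot\nabla U)\cdot(I+M)V+\nu\fs_M(U,V)+\int_\Gamma\eta V_2=0\quad\text{for all }V=PV\in H^1(\Omega),\label{mom}\\
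&\dd:=\big((I+\Mn)D\big)_2\big|_\Gamma=0.\label{kin}
\end{align}
The mean of $\dd$ vanishes automatically, by \eqref{div} and the choice of $c$. Schematically,
\begin{equation}\label{schem}
\fs_M(U,V)-\fs_0(U,V)=\int_\Omega F_1(M)\nabla U\,\nabla V+F_2(M)\nabla M\,\nabla U\,V,
\end{equation}
with $F_1,F_2$ analytic and $F_1(0)=0$. We also use
\begin{equation}\label{mu}
v=(I+M)U,\qquad \mu=Pv=(I+PM+Q\Mn)U,\qquad w=\bP v .
\end{equation}
The second expression for $\mu$ uses \eqref{div}. Conversely, for any divergence free $\mu$ it defines, by a Neumann series, a field $U$ satisfying \eqref{div}.

\subsection{Two identities}
Neither of the following identities uses \eqref{kin}. Differentiating $U=X_t+B\cdot\nabla X$ gives
$$(I+M)(U_t+B\cdot\nabla U)=v_t+(\curl v)B^\perp+\nabla\big(B\cdot v-\tfrac12|U|^2\big).$$
Since $\curl v=\curl w$, we obtain
\begin{equation}\label{weq}
\int_\Omega w_t\cdot V+\int_\Omega(\curl w)B^\perp\cdot V+\nu\fs_M(U,V)=0\qquad\text{if }V=\bP V.
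\end{equation}
For divergence free fields, $2Su:S\Psi=\curl u\,\curl\Psi+2\dv(\Psi\cdot\nabla u)$. Since $J(\curl u)\circ X=\curl w$, this gives
\begin{equation}\label{visc}
\fs_M(U,V)=\int_\Omega J^{-1}\curl w\,\curl\big(J^{-1}(I+M)^2V\big)+2\int_\Gamma J^{-1}\big((I+M)V\big)\times U_x .
\end{equation}

\section{Proof of Theorem \ref{thm1}: the Navier--Stokes equations on the damping time scale}
For a large index $s$ and a radius $\rho$ we define the \emph{top} and the \emph{low} norms
$$
\tn f_j^2=\sum_kW_k^2\|f_k\|_j^2,\quad W_k=\langle k\rangle^se^{\rho|k|},\qquad \lo f_j=\sum_k\langle k\rangle^8e^{\rho|k|}\|f_k\|_j .
$$
The subscript is omitted for functions of $x$ alone.

\subsection{A truncated system}
Let $N\ge\delta^{-10}$ and let $\Pi_N$ be the projection on $0<|k|\le N$. We keep \eqref{div} and \eqref{mom}, require $\eta=\Pi_N\eta$, and replace \eqref{kin} by $\Pi_N\dd=0$. That is,
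\begin{equation}\label{etat}
\eta_t=\Pi_N\big[\cT((I+\Mn)U)-(\Mn Y_t)_2\big]=\Pi_N\big[U_2+(\Mn D)_2\big]\qquad\text{on }\Gamma .
\end{equation}
This is solved for $\eta_t$ by a Neumann series. The data are $\Pi_N\eta_0$ and $\mu_0=\cE\Lambda(\xi_0\circ X_1)$, so that $w(0)=0$.

\begin{lemma}\label{local}
Fix $\nu$ and $\rho>0$.
\begin{enumerate}
\item If $\tn\mu_0$ is finite and $\lo{\Lambda^2\eta}$ is small at some time, the truncated system has a local solution from that time. It is continuous for $\tn\cdot_0$, and $\tn U_1,\tn{U_t}_{-1}\in L^2_t$.
\item A solution of \eqref{div}--\eqref{kin} with $\tn U_0\in L^\infty_t$, $\tn U_1\in L^2_t$ and $\sup_t\lo{\Lambda^2\eta}$ small is determined by its data.
\end{enumerate}
The smallness required does not depend on $\nu$ or $N$.
\end{lemma}

\begin{proof}
We write \eqref{mom} as $\int\mu_t\cdot V+\nu\fs_0(\mu,V)=\mathcal F(V)$, where
$$\mathcal F(V)=\nu\big(\fs_0(\mu,V)-\fs_M(U,V)\big)+\int_\Omega\big(M_tU-(I+M)B\cdot\nabla U\big)\cdot V-\int_\Gamma\eta V_2 .$$
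In this proof norms are summed in $\ell^2_k$ with a weight: $\langle k\rangle^4(1+|k|/N)^{s-4}e^{\rho|k|}$ for the first statement, and $\langle k\rangle^4e^{\rho'|k|}$, $\rho'\le\rho/2$, for the second. Both weights define algebras, uniformly in $N$, in which $M$ is small. Denote the difference of two states by a dot. Let $\mathsf g\in L^2_t$ be one plus the sum of their norms $\|U\|_1$, taken at the radius $\rho/2$ in the second case. From \eqref{mu}, \eqref{etat} and \eqref{schem},
\begin{align*}
\|\dot U\|_0+|\Lambda^{-1/2}\dot\eta_t|&\le C\big(\|\dot\mu\|_0+|\Lambda\dot\eta|\big),\qquad
\|\dot U\|_1+|\Lambda^{1/2}\dot\eta_t|\le C\big(\|\dot\mu\|_1+\mathsf g|\Lambda^{3/2}\dot\eta|\big),\\
|\dot{\mathcal F}(V)|&\le\Big(c'\nu\|\dot\mu\|_1+C\mathsf g\big(\|\dot\mu\|_0+|\Lambda^{3/2}\dot\eta|\big)\Big)\|V\|_1+C\|\dot\mu\|_1\|V\|_0^{1/2}\|V\|_1^{1/2},
\end{align*}
where $c'$ is small with $M$.

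If $N<\infty$, all the norms of $\dot\eta$ are equivalent. By Korn's inequality these bounds give a contraction in a small ball around the solution with $\mathcal F=0$ and $\eta$ constant, for a short time.

If $N=\infty$, we estimate $\|\dot\mu\|_0^2+|\Lambda\dot\eta|^2$ with $\rho'_t=-C'\mathsf g^2$ and $C'$ large. The decrease of $\rho'$ absorbs the terms $\mathsf g^2|\Lambda^{3/2}\dot\eta|^2$. By Gronwall's lemma the difference vanishes as long as $\rho'>0$, and the argument can be iterated.
\end{proof}

\subsection{The energy functional}
Let $n$ be the absolute number of derivatives lost in Proposition \ref{low} below. We fix $n_1=4n+100$ and $s\ge20n_1+r$, and set
$$K=\delta^{-1/n_1},\qquad \varrho=K^{-1}\log K,\qquad \iota=(\log K)^{-1/2},\qquad \chi_k=1+\delta^{9/4}|k| .$$
For a constant $L\ge1$, the radius $\rho$ is defined by
\begin{equation}\label{radius}
\rho_\tau=-Lg^2\rho,\quad \rho(0)=\varrho,\qquad g=g_0+\frac{\|w\|_{12,1}}{\eps\delta^{1/2}}+\frac{\|w\|_{12,\infty}^2}{\eps^2\delta^2},\quad g_0=1+\frac{\tn U_1}\eps .
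\end{equation}
As a function of $(t,\rho)$, $g$ is continuous and increasing in $\rho$. By Lemma \ref{local} it is locally square integrable in $t$ at the current radius. Hence \eqref{radius} is solvable by Carath\'eodory's theorem. With $\beta$ as in \eqref{beta}, the energy is
$$
\mathfrak E(t)=\sup_{[0,t]}\big(\tn U_0^2+\tn{\chi\eta}^2\big)+\int_0^{\nu t}\Big(\tn U_1^2+\tn{(\beta/\nu)^{1/2}\eta}^2+L\rho g^2\tn{k^{1/2}\chi\eta}^2\Big)d\tau .
$$
We assume that, for some $t_1\le T/\nu$,
\begin{equation}\label{boot}
\mathfrak E(t_1)\le A^2\eps^2,
\end{equation}
and we will improve $A$ to $A/2$. The constants are chosen in the order $A$, $L$, $\nu_0$. We write $C_0$ for constants independent of $A$ and $L$; for instance $\mathfrak E(0)\le C_0\eps^2$. No constant depends on $N$.

\subsection{The wave, the boundary layer and the current}
In this subsection $f=O(\gamma)$ means that at each time $|f|_{s-n}\le C\gamma$, where $n$ is an absolute integer which may increase from line to line. The same applies to $\|f\|_{s-n,j}$. We write $f=O_{\mathcal X}(\gamma)$ if $\|f\|_0=O(\gamma)$ and $\|f\|_1=O(\gamma g_0)$. Constants depend on $A$ but not on $L$.

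\begin{prop}\label{low}
Under \eqref{boot} we have, on $[0,t_1]$,
$$a=\fa^\Theta+O(\eps\delta^{1/2}),\qquad \|w-\cU e_1\|_0=O(\eps\delta^{3/2}),\qquad \int\|w\|_{s-n,1}^2d\tau\le C\eps^2\delta,\qquad\int g^2d\tau\le C .$$
\end{prop}

\begin{proof}
\textbf{Step 1: first bounds.} By \eqref{boot}, $\eta=O(\eps)$, $U=O_{\mathcal X}(\eps)$ and $\int g_0^2d\tau\le C$. The first formula in \eqref{etat} gives $\eta_t=O(\eps)$ and $\dd=O(\eps/N)$. The terms produced by $\dd$, and by the truncation of the data, are therefore $O(\eps\delta^{10}g_0)$. They are smaller than all the other errors, and we omit them.

By \eqref{mu}, $U=\mu+O_{\mathcal X}(\eps\delta)$. Also $\mu=w+\cE\cT\mu$ and $\eta_t=\cT\mu+O(\eps\delta)$. Hence
\begin{equation}\label{first}
U=\cE\eta_t+w+O_{\mathcal X}(\eps\delta),\qquad D=w+O_{\mathcal X}(\eps\delta),\qquad B=w+O_{\mathcal X}(\eps\delta).
\end{equation}

Let $\vartheta$ be harmonic in $\Omega(t)$, with flux $\psi\,dx$ through the boundary parametrized by $X$. Then
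$$\nabla(\vartheta\circ X)=\cE\psi-(I-\bP)\big[(J(I+M)^{-2}-I)\nabla(\vartheta\circ X)\big].$$
A Neumann series gives
\begin{equation}\label{neumann}
\|(\nabla\vartheta)\circ X-\cE\psi\|_{r',1}\lesssim\delta\|\cE\psi\|_{r',1},\qquad |r'|\le s-n .
\end{equation}
Applying this to $\Phi$, whose flux is $\cT((I+\Mn)U)$, we find
\begin{equation}\label{euler}
a=O(\eps),\quad \eta=h+O(\eps\delta),\quad \eta_t=\Lambda\xi+O(\eps\delta),\quad \|(\nabla\Phi)\circ X-\cE\Lambda\xi\|_1=O(\eps\delta).
\end{equation}
The field $U^{\rm r}=u^{\rm r}\circ X$ satisfies $\bP((I+M)U^{\rm r})=w$ and $(I-\bP)((I+\Mn)U^{\rm r})=0$. Therefore
\begin{equation}\label{urot}
\|U^{\rm r}-w\|_{r',j}\lesssim\delta\|w\|_{r',j},\qquad j=0,1,\quad 0\le r'\le s-n .
\end{equation}

\textbf{Step 2: a forced water wave system.} We test \eqref{weak} with $\nabla\vartheta$, where $\vartheta$ is harmonic. Since $u^{\rm r}$ is orthogonal to gradients at all times, the transport formula gives
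$$\int_{\Omega(t)} u^{\rm r}_t\cdot\nabla\vartheta=-\int_\bT h_t\,u^{\rm r}\cdot\nabla\vartheta\,dx .$$
This cancels the boundary term obtained when $\dv(u\otimes u-\nabla\Phi\otimes\nabla\Phi)$ is integrated by parts. Thus $\ff=(\Phi_t+\frac12|\nabla\Phi|^2)|_{\Gamma(t)}+h$ satisfies
\begin{equation}\label{force}
\int_\bT(\ff\circ X_1)\,\psi\,dx=\int_{\Omega(t)}\big(u\otimes u-\nabla\Phi\otimes\nabla\Phi-2\nu\nabla u\big):\nabla^2\vartheta .
\end{equation}
The pair $(h,\xi)$ solves \eqref{WW} with $\ff$ added to the second equation. By duality and \eqref{neumann} with a negative index, $\ff=O(\eps\delta g_0)$ modulo constants. Hence
\begin{equation}\label{slow}
a_t+i\Lambda^{1/2}a=O(\eps\delta g_0).
\end{equation}

\textbf{Step 3: the quadratic averages.} We call $f$ \emph{oscillatory} if $f=O(\eps\delta)$ and $\int_0^\tau f\,d\tau'=O(\eps\delta^2)$; for fields this refers to $\|\cdot\|_0$. We identify vectors with complex numbers and put $\mathsf e_k=e^{ikx+ky}$. By \eqref{euler}, up to $O(\eps\delta)$,
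$$Y=i\sum_{k>0}(a_k+\overline{a_{-k}})\mathsf e_k,\qquad Y_t=\sum_{k>0}k^{1/2}(a_k-\overline{a_{-k}})\mathsf e_k .$$
For these antiholomorphic fields, $MY_t=\overline{Y_t}\,Y_x$ and $Y_x\times Y_{xt}=\im(\overline{Y_x}\,Y_{xt})$. The terms of these products have the time frequencies $\pm\sqrt k\pm\sqrt l$. When such a frequency is not zero, its modulus is at least $(\sqrt k+\sqrt l)^{-1}$. Integrating by parts in $t$ and using \eqref{slow}, we see that the sum of these terms is oscillatory. The terms of frequency zero do not depend on $x$, and we get
\begin{align}
Y_x\times Y_{xt}\big|_\Gamma&=-\sum_k\sgn(k)|k|^{5/2}|a_k|^2+f^{\rm osc}+O(\eps\delta^2),\label{stress}\\
MY_t&=-u_Se_1+\text{oscillatory}+O(\eps\delta^2),\qquad u_S=\sum_k\sgn(k)|k|^{3/2}|a_k|^2e^{2|k|y},\nonumber
\end{align}
with $f^{\rm osc}$ oscillatory. The function $u_S$ is the Stokes drift.

Since $v=Y_t+MY_t+(I+M)^2B$ and $\bP Y_t=0$, we have $\bP B=w-\bP(MY_t)$ up to an error of size $\delta B$. On the other hand, $JB$ is tangent to $\Gamma$ and $\dv(JB)=-J_t$. So $(I-\bP)(JB)=-\nabla\pi_t$, where $\Delta\pi=J-1$ and $\pi_y|_\Gamma=0$. Both $\nabla\pi$ and $\nabla\pi_t$ are $O(\eps\delta)$, so $\nabla\pi_t$ is oscillatory. In conclusion
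\begin{equation}\label{B}
B=w+u_Se_1+B^{\rm osc}+B',\qquad \|B'\|_{r',0}\lesssim\delta\|B\|_{r',0}+\eps\delta^2,
\end{equation}
with $B^{\rm osc}$ oscillatory.

\textbf{Step 4: the boundary layer.} Let $V=\bP V$. On $\Gamma$ we have $(I+M)V=V_1X_x$ and $U=X_t+B_1X_x$. Hence
$$\big((I+M)V\big)\times U_x=V_1\big(\eta_{xt}+Y_x\times Y_{xt}+B_1X_x\times X_{xx}\big).$$
By \eqref{visc} and \eqref{first},
\begin{equation}\label{visc2}
\fs_M(U,V)=\int_\Omega\nabla w:\nabla V+2\int_\Gamma(\eta_{xt}+Y_x\times Y_{xt})V_1+\fs'(V),
\end{equation}
where $\|\fs'\|_{r',-1}\lesssim\delta\|w\|_{r',1}+\eps\delta^2g_0$.

Let $\mathcal S$ be the operator on the range of $\bP$ with form $\int\nabla w:\nabla V$. We define $w_b$ by $w_b(0)=0$ and
$$\langle(\partial_\tau+\mathcal S)w_b,V\rangle=-2\int_\Gamma(\eta_{xt}+f^{\rm osc})V_1+\nu^{-1}\int_\Omega\cU_y\,(B^{\rm osc})^\perp\cdot V .$$
The load $\eta_{xt}$ is $O(\eps)$, and its primitive in $\tau$ is $O(\nu\eps)$. The heat kernel gives $\|\cU\|_1\lesssim\eps^2$ and $\|\cU_{y\tau}\|_0\lesssim\eps^2\tau^{-3/4}$. So, after an integration by parts in $\tau$, the last density is oscillatory in $L^1_y$. We apply Lemma \ref{osc} with $\gamma=\nu$ to the first load, and with $\gamma=\delta$ to the other two. This gives
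\begin{equation}\label{wb}
\|w_b\|_0=O(\eps\delta^{3/2}),\qquad\|w_b\|_\infty=O(\eps\delta),\qquad \|w_b\|_1=O(\eps\delta^{1/2}).
\end{equation}

\textbf{Step 5: the remainder.} We fix an index $r'=s-n$ at which all the previous bounds hold, and write
$$w=\cU e_1+\zeta,\qquad\zeta=w_b+z .$$
Since $z(0)=0$, we may work on the maximal interval where
\begin{equation}\label{zboot}
\mathsf z(\tau):=\sup_{[0,\tau]}\|z\|_{r',0}^2+\int_0^\tau\|z\|_{r',1}^2d\tau'\le\eps^2\delta^2 .
\end{equation}
There $g_1=g_0+\|z\|_{r',1}/(\eps\delta)$ is bounded in $L^2_\tau$, and
$$\|w\|_{r',0}+\|B\|_{r',0}\lesssim\eps\delta,\qquad\|w\|_{r',1}\lesssim\eps\delta^{1/2}g_1,\qquad \|\zeta\|_{r',\infty}+\|B-\zeta\|_{r',1}\lesssim\eps\delta g_1 .$$

We split $\curl w=\curl\zeta-\cU_y$ in \eqref{weq}. For the first part,
$$\int_\Omega(\curl\zeta)B^\perp\cdot V=-\int_\Omega\zeta\otimes\zeta:\nabla V+\int_\Omega\zeta\cdot(\partial_y,-\partial_x)\big((B-\zeta)^\perp\cdot V\big).$$
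There are no boundary terms because all the fields are tangent to $\Gamma$. This functional of $V$ is bounded by $C\nu g_1\|\zeta\|_{r',0}$ in $\|\cdot\|_{r',-1}$. In the second part we insert \eqref{B}. The shear $(\cU+u_S)e_1$ gives nothing, since $\int V_2\,dx=0$ for each $y$. The term $B^{\rm osc}$ belongs to the equation of $w_b$. The terms $\zeta$ and $B'$ give at most $C\nu(\|\zeta\|_{r',0}+\eps\delta^2)$.

By \eqref{visc2} and \eqref{stress}, the remaining boundary load is the difference between $2\sum\sgn(k)|k|^{5/2}|a_k|^2$ and the stress in \eqref{current}. Altogether,
$$\|(\partial_\tau+\mathcal S)z\|_{r',-1}\lesssim g_1\big(\|z\|_{r',0}+\eps\delta^{3/2}\big)+\delta|a-\fa^\Theta|_2 .$$
The energy estimate and Gronwall's lemma give
\begin{equation}\label{z}
\mathsf z(\tau)\lesssim\eps^2\delta^3+\delta^2\int_0^\tau|a-\fa^\Theta|_2^2\,d\tau' .
\end{equation}

We return to \eqref{force}. By \eqref{first}, \eqref{euler} and \eqref{urot}, the symmetric part of its tensor, composed with $X$, is that of
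$$2\,\cU e_1\otimes\cE\Lambda\xi-2\nu\nabla\cE\Lambda\xi,$$
up to $C\big(\eps\|z\|_{r',0}+\nu\eps\delta^{1/2}g_1\big)$ in $\|\cdot\|_{r',0}$. By \eqref{neumann} we may replace $\nabla\vartheta$ by $\cE\psi$ at the same cost. Taking $\psi=e^{-ikx}$ in the main term, we find
$$\ff_k=-(4\nu k^2+2i\sigma_k)\xi_k+\ff'_k,\qquad |\ff'|_{r'-2}\lesssim\eps\|z\|_{r',0}+\nu\eps\delta^{1/2}g_1 .$$
We have $2i|k|^{1/2}\xi_k=a_k-\overline{a_{-k}}$, and $|\sigma_k|+|\partial_\tau\sigma_k|\lesssim\nu k^2$ by \eqref{current}. So Lemma \ref{avg} applies, and for a larger $n$
$$|a-\fa^\Theta|_{s-n}\lesssim\eps\delta^{1/2}+\delta^{-1}\int_0^\tau\|z\|_{r',0}\,d\tau' .$$
Together with \eqref{z} and Gronwall's lemma, this gives $\mathsf z\lesssim\eps^2\delta^3$, which improves \eqref{zboot}. The statement now follows from \eqref{wb} and $\|z\|_\infty^2\lesssim\|z\|_0\|z\|_1$.
\end{proof}

We record two consequences. Apply the inverse of the operator in \eqref{mu} separately to the two parts of $\mu=(\cE\cT\mu+\cU e_1)+\zeta$. This gives
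\begin{equation}\label{split}
U=U'+U'',\qquad\|U'\|_1=O(\eps),\qquad\|U''\|_0=O(\eps\delta^{3/2}).
\end{equation}
Next, let $\|\cdot\|_*$ be the norm dual to $\|V\|_0+\delta^{3/2}\|V\|_1$. Then
\begin{equation}\label{Ut}
\|U_t+\cE\Lambda h\|_{10,*}\lesssim\eps\delta g .
\end{equation}
Indeed, $(I+PM+Q\Mn)U_t=P((I+M)U_t)-Q(\Mn_tU)$, and the last term is $O(\eps\delta)$ in $\|\cdot\|_0$. By \eqref{mom} and \eqref{visc}, the first term is $-\cE\Lambda\eta$ plus a functional bounded by
$$C\nu\eps g\big(\delta^{1/2}\|V\|_1+\|V\|_\infty\big)\lesssim\eps\delta g\big(\|V\|_0+\delta^{3/2}\|V\|_1\big).$$
Finally, $PM+Q\Mn$ has norm $O(\delta)$ for $\|\cdot\|_{10,*}$.

\subsection{Estimates for the high frequencies}
Let $f^\flat$ and $f^\sharp$ be the parts of $f$ with $|k|\le K$ and $|k|>K$. We set
$$\pp=\cE\Lambda\xi^\flat,\qquad \mathsf M=\nabla\cE h^\flat,\qquad R=U-\pp .$$
Products are estimated by Lemma \ref{prod}. The factor of highest frequency, called \emph{high}, is measured in the top norm and treated as if it had the output frequency $k$. The others are measured in the low norm.

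\subsubsection*{The low factors}
By convexity, $e^{\rho|k|}\le1+|k|$ for $|k|\le K$. The frequencies $|k|>K$ contribute to a low norm at most $K^{12-s}\le\delta^{10}$ times a top norm with three derivatives fewer. Hence the previous subsection and the definition of $g$ give, with constants independent of $L$,
\begin{equation}\label{table}
\begin{aligned}
&\lo f_0+\lo f_\infty\lesssim\delta\quad\text{for }f=M,\nabla M,M_t,\pp,\nabla\pp,\qquad \lo{M-\mathsf M}_\infty+\lo{M_t-\nabla\pp}_\infty\lesssim\nu,\\
&\lo f_0\lesssim\nu,\qquad\lo f_\infty\lesssim\nu g^{1/2},\qquad\lo f_1\lesssim\delta^{3/2}g\qquad\text{for }f=R,D,\\
&\lo{U^\sharp}_0+g^{-1}\lo{U^\sharp}_1+\lo{Y^\sharp_t}_\infty\lesssim\delta^{10},\qquad \lo{D_2^\flat|_\Gamma}\lesssim\delta^3g^{1/2},\\
&\lo{U_t^\flat+\cE\Lambda h^\flat}_*+\lo{a_t^\flat+i\Lambda^{1/2}a^\flat}\lesssim\nu g .
\end{aligned}
\end{equation}
For $D_2^\flat$ we used that $D_2^\flat=-(\Mn D)_2^\flat$ on $\Gamma$.

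\subsubsection*{The high factors}
From now on constants may depend on $A$ and $L$. By \eqref{radius} and Proposition \ref{low}, $\rho$ is comparable to $\varrho$. For a weight $\varpi(k)$ we write
$$f\prec\varpi\quad\text{if }\int\tn{f/\varpi}^2d\tau\le C\eps^2,\qquad\qquad f\prec_\infty\varpi\quad\text{if }\sup_t\tn{f/\varpi}\le C\eps ,$$
the sums being restricted to the frequencies under discussion. Then \eqref{boot} gives
\begin{equation}\label{high}
\|U\|_0\prec_\infty1,\quad\|U\|_1\prec1,\quad\eta\prec_\infty\chi^{-1},\quad\eta\prec k^{-1}+\nu k^{1/2},\quad g\eta\prec q:=(\varrho k)^{-1/2}\chi^{-1}.
\end{equation}
The last bound allows a high factor $\eta$ to absorb one power of $g$ from a low factor. We have
\begin{equation}\label{q}
\begin{gathered}
k^{1/2}q\lesssim\delta^{-1/100}\chi^{-1},\qquad kq\lesssim\delta^{-5/4}\chi^{-1/2},\qquad k^{3/2}q\lesssim\delta^{-3},\\
q\le\iota\ \text{ if }|k|>K,\qquad k^{-1/2}\lesssim\delta^{1/2}\chi^{-1/2}\ \text{ if }|k|>1/\delta .
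\end{gathered}
\end{equation}
A high factor $M$, or an analytic function of $M$ vanishing at zero, counts as $k^{1/2}|\eta|$, $k|\eta|$ and $k^{3/2}|\eta|$ in $\|\cdot\|_0$, $\|\cdot\|_\infty$ and $\|\cdot\|_1$ respectively.

In the second formula of \eqref{etat}, the term $\Mn D$ is bounded by $\delta(\|U\|_\infty+|\eta_t|)$ if $D$ is high, and by $\nu g^{1/2}k|\eta|$ if $M$ is high. We absorb $\delta|\eta_t|$. Let $\tilde D$ denote any product of $D$ with an analytic function of $M$. If $M$ is high in this product, $\|\tilde D\|_1$ counts as $\nu g^{1/2}k^{3/2}|\eta|+\delta^{3/2}gk|\eta|$. Using \eqref{q} and $\tn U_\infty\lesssim\eps g^{1/2}$, we obtain
\begin{equation}\label{D}
|\eta_t|+k^{-1/2}\|\tilde D\|_1\prec k^{-1/2}+\delta^{3/4}\chi^{-1/2},\qquad g^{1/2}\|\tilde D\|_\infty\prec1 .
\end{equation}

\subsubsection*{The good unknown}
We remove from $\mu$ the term $MU^\flat$, which is too rough, and define
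$$m=P(U+MU^\sharp)^\sharp,\qquad E=U^\sharp-m=-\big(Q(\Mn U)+P(MU^\sharp)\big)^\sharp .$$
Below, $m_2$ denotes the trace $\cT m$. By \eqref{piola}, $\|Q(\Mn U)\|_1\lesssim\|\Mn:\nabla U\|_0$. Whenever $U$ is a low factor we split it as $\pp+R$. This gives
\begin{equation}\label{E}
\|E\|_1\prec\delta+\delta k^{1/2}q+\delta^{3/2}kq+\delta^{10}k^{3/2}q\lesssim\delta^{1/4}.
\end{equation}
If we use \eqref{split} instead, with $\|Q(\Mn U')\|_0\lesssim k^{-1}\|\Mn:\nabla U'\|_0$, we get
\begin{equation}\label{Einf}
\|E\|_0\prec_\infty\delta+\delta^{5/2}k\chi^{-1}\lesssim\delta^{1/4}.
\end{equation}
For $K<|k|\le4/\delta$, \eqref{E} gives $\|E\|_1\prec\delta k^{1/2}$. In this range we also have $\|M\tilde D\|_0+\|M\tilde D\|_\infty\prec\delta+\nu kq\lesssim\delta$. Hence, by \eqref{etat},
\begin{equation}\label{lead}
k^{1/2}\|E\|_0+|\eta_t-m_2|+\|D-(m-\cE m_2)\|_0+\|M\tilde D\|_0\prec\delta\qquad(K<|k|\le4/\delta).
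\end{equation}
We distinguish two overlapping ranges,
$$\mathrm I=\{3K<|k|\le3/\delta\},\qquad\mathrm{II}=\{|k|>1/\delta\}.$$

\subsubsection*{Estimates for the velocity}
Since $(I+M)U_t=(U+MU^\sharp)_t-M_tU^\sharp+MU_t^\flat$, equation \eqref{mom} reads, for $|k|>K$,
\begin{equation}\label{meq}
\int_\Omega m_t\cdot V+\nu\fs_0(m,V)+\int_\Gamma\eta V_2=(I_1+I_2+I_3+I_4)(V),
\end{equation}
where
$$I_1=\nu\big(\fs_0(m,\cdot)-\fs_M(U,\cdot)\big),\quad I_2=M_tU^\sharp,\quad I_3=-MU_t^\flat,\quad I_4=-(I+M)B\cdot\nabla U .$$
We claim that
\begin{equation}\label{Fest}
\Big\|\sum I_i\Big\|_{-1}\prec\nu\iota\ \text{ in II},\qquad\Big\|\sum I_i-\cB_1\Big\|_{-1}\prec\nu\iota\ \text{ in I},
\end{equation}
where $\cB_1=P\big[(\nabla\pp)\,\cE m_2+(\nabla\cE\eta)\,\cE\Lambda h^\flat\big]$. All the bounds that follow are in $\|\cdot\|_{-1}$.

\emph{The term $I_1$.} The right side of \eqref{schem} is bounded by $\delta\|U\|_1$ if $U$ is high, and by $\delta k^{1/2}|\eta|+\delta^{3/2}gk|\eta|$ otherwise. With \eqref{E}, $I_1\prec\nu\delta^{1/4}$.

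\emph{The term $I_2$.} If $M_t$ is high, it is bounded by $\delta^{10}|\eta_t|$. Otherwise it is $\prec\delta k^{-2}$, which suffices in II. In I it equals $(\nabla\pp)m$ up to $\prec\nu/k$, by \eqref{table} and \eqref{lead}.

\emph{The term $I_3$.} Here $M$ is necessarily high. We replace $U_t^\flat$ by $-\cE\Lambda h^\flat$. The error is bounded by
$$\nu g\,k|\eta|\,(k^{-1}+\delta^{3/2})\prec\nu(q+\delta^{3/2}kq)\lesssim\nu\iota .$$
What remains is the second term of $\cB_1$. It is bounded by $\delta k^{-1/2}|\eta|\prec\delta k^{-3/2}+\delta\nu$, which suffices in II.

\emph{The term $I_4$.} It has the form $\tilde D\,\nabla U$. If $U$ is high, it is bounded by $\lo{\tilde D}_0k^{-1/2}\|U\|_1\prec\nu k^{-1/2}$. Otherwise we write $U=\pp+R$. For $R$ we integrate by parts, mode by mode:
$$\Big|\int\tilde D\,R_y\,V\,dy\Big|\le\|R\|_0\big(\|\tilde D\|_1\|V\|_\infty+\|\tilde D\|_\infty\|V\|_1\big)+\|R\|_\infty\|\tilde D\|_\infty\|V\|_\infty .$$
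By \eqref{D} this is $\prec\nu(k^{-1/2}+\delta^{3/4})$, and the term with $R_x$ is smaller. The term with $\pp$ is bounded by $\delta k^{-1}\|\tilde D\|_0\prec\delta k^{-3/2}$, which suffices in II. In I it equals $-(\nabla\pp)(m-\cE m_2)$ up to $\prec\nu/k$, by \eqref{lead}. Adding the four terms proves \eqref{Fest}.

\subsubsection*{Estimates for the interface}
For $K<|k|\le N$, the first formula in \eqref{etat} and the definition of $m$ give
\begin{equation}\label{etaeq}
\eta_t-m_2=J_1+J_2+J_3-D_2^\flat\Lambda\eta-D_1^\flat\eta_x\qquad\text{on }\Gamma,
\end{equation}
where
$$J_1=\cT\big((\Mn-M)U^\sharp\big),\qquad J_2=-\big(Q(\Mn U^\flat)\big)_2,\qquad J_3=-(\Mn Y_t^\sharp)_2 .$$
In II we use \eqref{D} and $|J_2|\lesssim k^{-1/2}\|\Mn:\nabla U^\flat\|_0$ to obtain
$$J_1,J_3\prec\delta k^{-1/2}+\delta^{7/4}\chi^{-1/2}+\delta^{10}kq,\qquad J_2\prec\delta q+\delta^{3/2}k^{1/2}q,\qquad D_2^\flat\Lambda\eta\prec\delta^3kq .$$
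By \eqref{q} it follows that
\begin{equation}\label{fII}
\eta_t-m_2+D_1^\flat\eta_x\prec\delta^{5/4}\chi^{-1/2}\qquad(1/\delta<|k|\le N).
\end{equation}
In I we replace $M$, $U^\sharp$ and $Y_t^\sharp$ by $\mathsf M$, $m$ and $\cE m_2$ in $J_1$ and $J_3$. By \eqref{table} and \eqref{lead} the error is $\prec\nu$. In $J_2$ we replace $U^\flat$ by $\pp$. Since $(Qf)_2=f_2-\cT f$ on $\Gamma$, the error is bounded by $\|\Mn R^\flat\|_\infty\prec\nu kq$. The last two terms of \eqref{etaeq} are also $\prec\nu kq$. Therefore
\begin{equation}\label{fI}
\eta_t-m_2-\cB_2\prec\nu\iota k\qquad\text{in I},
\end{equation}
where $\cB_2=\cT\big((\mathsf M^\natural-\mathsf M)m\big)-\big(Q((\nabla\cE\eta)^\natural\pp)\big)_2-(\mathsf M^\natural\cE m_2)_2$.

\subsubsection*{The normal form}
Let $Z=(m,\eta)$ and $\|Z\|_j=\|m\|_j+k^j|\eta|$ for $j=-1,0,1$. In I we have $\|Z\|_0\prec_\infty1$ and $\|Z\|_1\prec1$, and we have shown that
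$$Z_t=\cL Z-\nu\mathcal AZ+\cB Z+\mathcal G,\qquad\|\mathcal G\|_{-1}\prec\nu\iota .$$
Here $\cL Z=(-\cE\Lambda\eta,m_2)$, $\mathcal AZ=(\fs_0(m,\cdot),0)$ and $\cB=(\cB_1,\cB_2)$.

At frequency $k$, $\cL$ is skew-adjoint. Its eigenvalues are $0$, on the vortical fields, and $\pm i|k|^{1/2}$. The eigenvectors for the latter have the profile $e^{|k|y}$. So the spectral projections $\Pi_\varsigma$ are uniformly bounded for the three norms. With $a_j^+=a_j$ and $a_j^-=\overline{a_{-j}}$, we can write
$$(\cB Z)_k=\sum_{0<|j|\le K}\sum_\pm a_j^\pm\,\cB^\pm_{j,l}Z_l,\qquad l=k-j .$$
The operators $\cB^\pm_{j,l}$ see $m$ only through integrals against exponentials $e^{\alpha y}$ with $\alpha$ comparable to $|k|$. The fields they produce are projections of such exponentials. Hence
$$\|\cB^\pm_{j,l}Z\|_1\lesssim j^2k^{5/2}\|Z\|_{-1},$$
and so their norm is $O(j^2k^{1/2})$ for each of the three norms.

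For $5K<|k|\le1/\delta$ we define $(\cN Z)_k$ by the same sum, with $\cB^\pm_{j,l}$ replaced by
$$\sum_{\varsigma,\varsigma'}\frac{\Pi_\varsigma\,\cB^\pm_{j,l}\,\Pi_{\varsigma'}}{\varsigma'-\varsigma\mp i|j|^{1/2}} ,$$
where $\varsigma$ and $\varsigma'$ run over the eigenvalues at the frequencies $k$ and $l$. For other $k$ we put $(\cN Z)_k=0$. The denominators are at least $1/2$ in modulus. If $\varsigma\varsigma'=0$, this holds because $|k|,|l|>4|j|\ge4$. Otherwise it is the absence of three-wave resonances:
\begin{equation}\label{three}
\big|\,|k|^{1/2}\pm|l|^{1/2}\pm|j|^{1/2}\big|\ge2-\sqrt2\qquad\text{if }k=l+j,\ klj\ne0 .
\end{equation}
So $\cN$ has norm $O(\delta k^{1/2})$. Since $g$ is bounded in $L^2_\tau$,
\begin{equation}\label{Nsmall}
\|\cN Z\|_0\prec_\infty\delta^{1/2},\qquad\|\cN Z\|_1\prec\delta^{1/2},\qquad g(\rho k)^{1/2}\|\cN Z\|_0\prec\varrho^{1/2}.
\end{equation}
For $5K<|k|\le1/\delta$, the unknown $\tilde Z=Z-\cN Z$ solves
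$$\tilde Z_t-\cL\tilde Z+\nu\mathcal A\tilde Z=\mathcal G-\nu\mathcal A\cN Z-\cN(Z_t-\cL Z)-\cN'Z ,$$
where $\cN'$ is $\cN$ with $a$ replaced by $a_t+i\Lambda^{1/2}a$. In $\|\cdot\|_{-1}$ the last three terms are respectively
$$\prec\nu\delta k^{1/2},\qquad\prec\delta k^{1/2}(\nu+\delta k^{-3/2}),\qquad\lesssim\nu gk^{-1/2}\|Z\|_0\prec\nu k^{-1/2}.$$
All of them are $\prec\nu\iota$.

\subsection{Closing the estimates}
\subsubsection*{Frequencies $|k|>5K$}
We rename $\tilde Z$ as $(m,\eta)$. It solves \eqref{meq} with a right side $F$, and $\eta_t=m_2+f$ for $|k|\le N$, where
$$\|F\|_{-1}\prec\nu\iota,\qquad f=f'+f''-\Pi\big(D_1^\flat\,\partial_x\Pi\eta\big).$$
Here $\Pi$ is the projection on $1/\delta<|k|\le N$. The term $f'\prec\nu\iota k$ is supported in $|k|\le2/\delta$; it contains the part of $\Pi(D_1^\flat\eta_x)$ in which $\eta$ has frequency at most $1/\delta$. The term $f''\prec\delta^{5/4}\chi^{-1/2}$ is supported in II. In particular $f/k\prec\nu\iota$.

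For each $k$, and a small absolute constant $c_0$, let
$$\mathsf E_k=\|m\|_0^2+\chi^2|\eta|^2+c_0\beta\re(m,\cE\eta)_{L^2_y}.$$
Since $\beta\le k^{1/2}$, this is comparable to $\|m\|_0^2+\chi^2|\eta|^2$. We test \eqref{meq} with $m$, and Korn's inequality gives the dissipation $\nu\|m\|_1^2$. We test it with $\beta\cE\eta$, which gives the dissipation $\beta|\eta|^2$, with errors bounded by
$$\beta\Big(k^{1/2}|\eta|\big(\nu\|m\|_1+\|F\|_{-1}\big)+k^{-2}\|m\|_1^2+k^{-3/2}\|m\|_1|f|\Big).$$
The weight $\chi$ produces $2(\chi^2-1)\re(\bar\eta m_2)\lesssim\delta^{9/4}k^{1/2}\chi|\eta|\|m\|_1$. We now use Young's inequality and $\beta\le\min(\nu k^2,k^{1/2},1/(\nu k))$. With absolute constants $c_1,C_1$,
\begin{equation}\label{mode}
\frac{d\mathsf E_k}{dt}+c_1\big(\nu\|m\|_1^2+\beta|\eta|^2\big)\le\frac{C_1}\nu\Big(\|F\|_{-1}^2+\frac{|f|^2}{k^2}\Big)+C_1\nu\delta^{1/2}k\chi^2|\eta|^2+2\chi^2\re(\bar\eta f).
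\end{equation}
For $|k|>N$ this holds with $\eta=f=0$.

We multiply by $W_k^2$ and sum. By \eqref{radius}, the left side gains the term
\begin{equation}\label{CK}
2L\nu g^2\rho\sum_k|k|\,W_k^2\,\mathsf E_k .
\end{equation}
The first term on the right of \eqref{mode} integrates in time to at most $C\iota^2\eps^2$. The second is absorbed by \eqref{CK}, because $\rho\gg\delta^{1/4}$. It remains to treat the three parts of $f$ in the last term.

For $|k|\le2/\delta$ we have $\chi\le2$ and $\beta\ge\nu k^2/2$. So $f'$ costs a fraction of the dissipation $\beta|\eta|^2$ plus $C\iota^2\eps^2$.

Write $f''=\delta^{5/4}\chi^{-1/2}\varphi$, so that $\varphi\prec1$. Then
$$2\chi^2|\eta||f''|\le\delta^{1/4}\big(\nu|\varphi|^2+\chi^3|\eta|^2\big).$$
If $1/\delta<|k|\le1/\nu$, then $\chi\le2$ and $\beta\ge1/2$. If $|k|>1/\nu$, then $\chi\le2\nu k$. Thus $\delta^{1/4}\chi^3|\eta|^2$ is absorbed, in the first case by the dissipation and in the second by \eqref{CK}.

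For the transport term we use that $D_1^\flat$ is real and symmetrize in the two frequencies $k,l$ of $\eta$. With $\tilde W=\chi W$ and $j=k-l$,
$$|\tilde W_k^2\,l-\tilde W_l^2\,k|\le C_0\,\tilde W_k\tilde W_l\,|j|e^{\rho|j|}(1+\rho|k|)\qquad(|j|\le K,\ |k|>1/\delta).$$
Since $\rho|k|\ge1$, this term is at most $C_0\lo D_\infty\,\rho\sum|k|W_k^2\mathsf E_k$. By \eqref{table}, $\lo D_\infty\le C(A)\nu g^2$ with $C(A)$ independent of $L$. We now choose $L=L(A)$ so large that the term is absorbed by half of \eqref{CK}.

We integrate in time and return to $(U,\eta)$ by \eqref{E}, \eqref{Einf} and \eqref{Nsmall}. The frequencies $|k|>5K$ contribute at most $C_0\eps^2+C\iota^2\eps^2$ to $\mathfrak E(t_1)$.

\subsubsection*{Frequencies $|k|\le5K$}
By \eqref{first}, \eqref{euler} and Proposition \ref{low}, $\eta$ and $U$ coincide with $\re\fa^\Theta$ and $\cE\Lambda^{1/2}\im\fa^\Theta$ up to $C\eps\delta^{1/2}$, at the index $s-n$. For $U$ this holds in $L^\infty_\tau$ for $\|\cdot\|_0$ and in $L^2_\tau$ for $\|\cdot\|_1$. We have $|\fa^\Theta_k|\le|a^0_k|$, $\varrho\le\lambda/2$ and $e^{\varrho|k|}\le K^5$. For the last term of $\mathfrak E$ we use that, by \eqref{radius},
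$$\int L\rho g^2|k|e^{2\rho|k|}d\tau\le\tfrac12e^{2\varrho|k|}.$$
Hence these frequencies contribute at most $C_0\eps^2+CK^{2n+20}\delta\eps^2\le C_0\eps^2+C\delta^{1/2}\eps^2$.

\subsection{Passing to the limit}
We have proved that $\mathfrak E(t_1)\le(C_0+C(A)\iota^2)\eps^2$. We take $A^2=8C_0$ and then $\nu_0$ small. This improves \eqref{boot} to $A/2$. While \eqref{boot} holds, the solution has a limit at the final time and can be continued by Lemma \ref{local}. So the truncated solutions exist on $[0,T/\nu]$, with bounds and a positive radius of analyticity that do not depend on $N$.

By the Aubin--Lions lemma, along a subsequence $U$ converges in $L^2_tL^2_{\rm loc}$ and $\eta$ converges uniformly, both with all their tangential derivatives. By \eqref{etat}, $\eta_t$ converges in $L^2_t$. Moreover $\nabla U$ and $U_t$ converge weakly, and $\dd\to0$. The limit therefore solves \eqref{div}--\eqref{kin}, and it is unique by Lemma \ref{local}.

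For each $t$, $U(t)$ converges weakly in $L^2$, so the bounds of Proposition \ref{low} persist. The first of them is the first estimate of Theorem \ref{thm1}. The second gives the estimate for $u^{\rm r}$, by \eqref{urot} and because $X_2-h(X_1)=y+O(\delta)$ and $\|\cU_y\|_0\lesssim\eps\delta$. \qed

\section{Proof of Theorem \ref{thm2}: the Dias--Dyachenko--Zakharov system}
\subsection{The equations on the interface}
Let $\mathsf b=\Phi_y|_{\Gamma(t)}=(G(h)\xi+h_x\xi_x)/(1+h_x^2)$. The system \eqref{DDZ} is \eqref{WW} with $2\nu h_{xx}$ added to the first equation and $2\nu(\Phi_{xx}+\mathsf bh_{xx})$ added to the second. Differentiating the traces of $\Phi_x$ and $\Phi_y$, we find
$$\Phi_{xx}+\mathsf bh_{xx}=\xi_{xx}+\mathcal V,\qquad\mathcal V=\frac{h_x^2(\mathsf bh_{xx}-\xi_{xx})-2h_x\mathsf b_x}{1+h_x^2}.$$
We use the following result of Berti, Maspero \& Ventura \cite[Theorem 1.2]{BMV}. For a half-integer $s\ge7/2$, the map $h\mapsto G(h)\in\mathcal L(H^s,H^{s-1})$ is analytic on the complex $h\in H^s$ with $|h|_{7/2}$ small, and
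$$|G(h)\xi|_{s-1}\lesssim|\xi|_s+|h|_s|\xi|_{7/2}.$$
Cauchy's formula for $z\mapsto G(zh)\xi$ then bounds the Taylor remainder of order $j\ge1$ in $H^{s-1}$ by
\begin{equation}\label{tame}
C|h|_{7/2}^{j-1}\big(|h|_{7/2}|\xi|_s+|h|_s|\xi|_{7/2}\big).
\end{equation}
The second order nonlinear terms have small coefficients. So small solutions exist locally, by contraction in $C_tH^s\cap L^2_tH^{s+1}$ (compare \cite[Theorem 1.1]{GS}), and they persist while they remain small in $H^s$.

\subsection{A modified energy}
Let $s>10$ be a half-integer. We put
$$K_0=\delta^{-3/2},\qquad\ell=\min(\Lambda,K_0)^{1/2},\qquad Z=h+i\ell\xi ,$$
so that $Z_k=a_k$ for $|k|\le K_0$. We assume that $|Z|_{10}\lesssim\delta$ and differentiate $|Z|_s^2$.

The linear viscous terms give $-4\nu|Z|_{s+1}^2$. The linear inviscid terms cancel for $|k|\le K_0$, and the rest of them is at most $CK_0^{-3/2}|Z|^2_{s+1}$. Next, $|\ell\mathcal V|_{s-1}\lesssim K_0^{1/2}\delta|Z|_{s+1}$. These two contributions are $O(\nu\delta^{1/4})|Z|_{s+1}^2$. By \eqref{tame}, the inviscid terms of order three and higher are bounded by $C|Z|_{10}^2|Z|_{s+1}$ in $H^{s-1/2}$.

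The quadratic terms of $h_t$ and $\xi_t$ at the frequency $k=j+l$ are
$$(kj-|k||j|)\,\xi_jh_l\qquad\text{and}\qquad\tfrac12(jl+|j||l|)\,\xi_j\xi_l .$$
They lose one derivative in $Z$. Let $k_{\max}$ and $k_{\min}$ be the largest and the smallest of $|k|,|l|,|j|$. The triads with $k_{\max}>K_0$ contribute at most $C\delta K_0^{-1}|Z|_{s+1}^2=C\nu\delta^{1/2}|Z|_{s+1}^2$.

The other triads give a cubic form in $(a,\bar a)$. Its coefficients are $O(k_{\max}^{2s}k_{\min}^2)$, unless one input frequency is at most a tenth of the other two frequencies. If that input is $h$, the coefficient vanishes. If it is $\xi_j$, its contribution to $\partial_ta_k$ is
$$kj\,\xi_ja_l-|k||j|\,\xi_j\overline{a_{-l}}+O(j^2)|\xi_j|\big(|a_l|+|a_{-l}|\big).$$
After symmetrization in $k$ and $l$, the first term has the coefficient $\frac12j(|k|^{2s}k-|l|^{2s}l)=O(k^{2s}j^2)$. The second gives monomials whose time frequency is $|k|^{1/2}+|l|^{1/2}\pm|j|^{1/2}\ge|k|^{1/2}$.

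We divide each monomial by its time frequency, which is possible by \eqref{three}. This produces a cubic form $E_3$ whose derivative along the linear inviscid flow cancels these triads. Its coefficients are $O(k_{\max}^{2s+1/2}k_{\min}^2)$ and are supported in $k_{\max}\le K_0$. Thus $|E_3|\lesssim\delta^{1/4}|Z|_s^2$. In $dE_3/dt$, the viscous terms and the terms of order three or more contribute $O(\nu\delta^{1/4})|Z|^2_{s+1}$. The quadratic terms contribute at most $C|Z|_{10}^2|Z|_{s+1/2}|Z|_{s+1}$. Therefore
\begin{equation}\label{ddzE}
\frac d{dt}\big(|Z|_s^2+E_3\big)+2\nu|Z|_{s+1}^2\le C|Z|_{10}^2|Z|_{s+1/2}|Z|_{s+1}\le\nu|Z|^2_{s+1}+C\nu\Big(\frac{|Z|^2_{10}}\nu\Big)^4|Z|_s^2 .
\end{equation}

\subsection{Closing the estimates}
We take $s$ large, and a constant $C_0$ such that $|a^0|_{11}\le C_0\eps$. As long as $|Z|_{10}\le2C_0\eps$ and $t\le T/\nu$, \eqref{ddzE} gives $|a|_{s-1/2}\le|Z|_s\lesssim\eps$. We apply Lemma \ref{avg} with $\sigma_k=d_k=0$ and $\mathcal R=2i\nu\Lambda^{1/2}\mathcal V$, which is $O(\nu\eps\delta)$. It gives
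$$|a-\fa|_{s-n}\lesssim\eps\delta .$$
This improves the bound on $|Z|_{10}$ and proves the estimate of Theorem \ref{thm2}.

We may enlarge $T$, depending on $\kappa$, so that $|Z(T/\nu)|_{11}$ is as small a multiple of $\delta$ as we wish. From then on, \eqref{ddzE} with the index $21/2$ shows that $|Z|_{10}$ remains such a multiple of $\delta$. Then \eqref{ddzE} with the index $s$ shows that $|Z|_s^2+E_3$ decreases. So the solution is global. \qed

\subsection{Proof of Corollary \ref{cor}}
By \eqref{current} and \eqref{Theta}, $|\Theta_k|\lesssim|k|\eps^2/\nu$. With the two theorems, this proves the first statement.

In the second statement $\Theta_k=\kappa^2\theta_k(\tau)$, where $\theta_k$ is continuous, does not depend on $\nu$, and vanishes at $0$. By the two theorems the limit exists and equals
$$\max_{0\le\tau\le T}\Big(\sum_k|b_k|^2e^{-4k^2\tau}\big|1-e^{-i\kappa^2\theta_k(\tau)}\big|^2\Big)^{1/2}.$$
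For $k\neq0$, the function $\theta_k$ is the convolution of
$$\sum_{l>0}l^{5/2}\big(|b_l|^2-|b_{-l}|^2\big)e^{-4l^2\tau}$$
with a kernel that has the strict sign of $k$ for $\tau>0$. If $|b_l|=|b_{-l}|$ for all $l$, the limit is zero. Conversely, suppose that the limit is zero and $b_k\ne0$. Then $\theta_k=0$ on $[0,T]$. By Titchmarsh's convolution theorem the Dirichlet series vanishes on $[0,T]$, and hence so do its coefficients. \qed

\appendix
\section{Functional spaces}\label{appA}
\subsection*{Projections}
For $k=0$, both $P$ and $\bP$ send $f$ to $(f_1,0)$, and $\cT f=0$. For $k\ne0$ we have $Qf=\nabla\pi$, where $\Delta\pi=\dv f$ and $\pi|_\Gamma=0$. Moreover
$$(\cE\psi)_k=(i\sgn k,1)\,\psi_ke^{|k|y},\qquad(\cT f)_k=\int_{-\infty}^0f_k\cdot(-ik,|k|)\,e^{|k|y}dy,\qquad P=\bP+\cE\cT .$$
These formulas and the scaling $y\mapsto|k|y$ give, uniformly in $k\ne0$,
$$\|\cE\psi\|_0+k^{-1}\|\cE\psi\|_1\lesssim k^{-1/2}|\psi|,\qquad|\cT f|\lesssim\min\big(k^{1/2}\|f\|_0,\|f\|_\infty\big),\qquad\|Qf\|_1\lesssim\|\dv f\|_0 .$$
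In particular $P$, $Q$ and $\bP$ are uniformly bounded for $\|\cdot\|_j$, $j=-1,0,1$. Korn's inequality in the half plane gives $\fs_0(f,f)\gtrsim\|f\|_1^2$, uniformly in $k\neq0$.

\subsection*{Products}
A positive weight $\varpi$ is \emph{admissible} if $\varpi(k)\le C\langle k-l\rangle^6\varpi(l)$ for all $k,l$. The weights used in Section 3, and their inverses, are admissible uniformly in $\nu$.

\begin{lemma}\label{prod}
Let $\varpi$ be admissible and $|f_k|\le\sum_{l+j=k,\,|j|\le|l|}\langle j\rangle^2|\alpha_l||\gamma_j|$. Then $\tn{\varpi f}\lesssim\tn{\varpi\alpha}\,\lo\gamma$.
\end{lemma}
\begin{proof}
In the sum, $\varpi(k)W_k\le C2^s\,\varpi(l)W_l\,\langle j\rangle^6e^{\rho|j|}$. We conclude by Young's convolution inequality.
\end{proof}

Products of more factors are treated by iteration. The constants grow at most geometrically with the number of factors. So the rule extends to power series in $M$ when $\lo M_\infty$ is small.

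\section{Two averaging lemmas}
Write \eqref{WW} as $a_t=\mathcal W(a)$. We use the formal Birkhoff normal form of Dyachenko \& Zakharov \cite{DZ} and Craig \& Worfolk \cite{CW}, as stated in \cite[Theorem 1.4]{BFP}. It says that a formal near-identity transformation removes the cubic terms of the Hamiltonian and reduces its quartic terms to
$$\frac1{4\pi}\sum_k|k|^3\big(\mathcal I_k^2-2\mathcal I_k\mathcal I_{-k}\big)+\frac1\pi\sum_{kl>0,\ |l|<|k|}|k|\,l^2\,\big(\mathcal I_k-\mathcal I_{-k}\big)\mathcal I_l .$$
In our normalization the actions are $\mathcal I_k=\pi|k|^{-1/2}|a_k|^2$. The derivative of this expression with respect to $\mathcal I_k$ is \eqref{omega}.

\begin{lemma}\label{avg}
There is an absolute $n$ with the following property. Let $r\ge2n$, and suppose that on $[0,t_1]\subset[0,T/\nu]$ we have $|a|_r\lesssim\eps$, $a(0)=a^0$ and
$$\partial_ta_k=\mathcal W(a)_k-(2\nu k^2+i\sigma_k)a_k+d_k\overline{a_{-k}}+\mathcal R_k ,$$
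where $\sigma_k(t)$ is real and $|\sigma_k|+|d_k|+|\partial_\tau d_k|\lesssim\nu k^2$. Then, with $\Theta_k=\int_0^t\sigma_k\,dt'$,
$$|a(t)-\fa^\Theta(t)|_{r-n}\lesssim\mathsf r(t):=\eps\delta+\int_0^t|\mathcal R|_r\,dt' .$$
\end{lemma}

\begin{proof}
A nonzero number $\pm|k_1|^{1/2}\pm\dots\pm|k_4|^{1/2}$ is an algebraic integer of degree at most $16$. Its conjugates are bounded by $4\max|k_i|^{1/2}$, so its modulus is at least $(4\max|k_i|^{1/2})^{-15}$. Let $\tilde a$ be the image of $a$ under the cubic Taylor polynomial of the normalizing transformation. By this bound and \eqref{three}, the coefficients of the polynomial grow at most like a fixed power of the frequencies.

All the following estimates hold with the loss of a fixed number of derivatives. We have $\tilde a=a+O(\eps^2)$ and, by \eqref{tame},
$$\partial_t\tilde a_k=-\big(i|k|^{1/2}+2\nu k^2+i\sigma_k+i\omega_k(a)\big)\tilde a_k+d_k\overline{\tilde a_{-k}}+O(\eps^4+\nu\eps^2+|\mathcal R|_r).$$
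Subtracting $d_k\overline{\tilde a_{-k}}/(2i|k|^{1/2})=O(\nu\eps)$ from $\tilde a_k$ removes the term with $d_k$, with an error of the same form. The error integrates in time to $O(\mathsf r)$. Since $\sigma_k$ and $\omega_k$ are real, Duhamel's formula gives
$$a_k(t)=a_k^0\exp\Big(-2\nu k^2t-i|k|^{1/2}t-i\Theta_k-i\int_0^t\omega_k(a)\,dt'\Big)+O(\mathsf r).$$
In particular $|a_k|=e^{-2\nu k^2t}|a_k^0|+O(\mathsf r)$. As $\omega_k$ depends only on the moduli, $\omega_k(a)$ equals $\omega_k(e^{-2\nu t\Lambda^2}a^0)$ up to $Ck^3\eps\mathsf r$. Making this replacement in the exponential costs $O(\eps^2\mathsf r\,t)=O(\mathsf r)$.
\end{proof}

\begin{lemma}\label{osc}
Fix a frequency $k$. Let $z_\tau+\mathcal Sz=F$ and $z(0)=0$. Suppose that, for some $0<\gamma\le1$ and all $\tau\le T$,
$$|F(V)|\le\alpha\|V\|_\infty,\qquad\Big|\int_0^\tau F(V)\,d\tau'\Big|\le\gamma\alpha\|V\|_\infty .$$
Then $\|z\|_0\lesssim\gamma^{3/4}\alpha$ and $\|z\|_1\lesssim\gamma^{1/4}\alpha$, uniformly in $k$.
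\end{lemma}

\begin{proof}
The operator $\mathcal S$ is self-adjoint and nonnegative, and its form norm is equivalent to $\|\cdot\|_1$. We use the spectral theorem and $\|V\|^2_\infty\lesssim\|V\|_0\|V\|_1$. They show that a functional $H$ with $|H(V)|\le\|V\|_\infty$ satisfies
$$\|\mathcal S^ie^{-\tau\mathcal S}H\|_j\lesssim\tau^{-i-j/2-1/4},\qquad i,j\in\{0,1\},\quad\tau\le T .$$
In Duhamel's formula we use $i=0$ where $\tau-\tau'<\gamma$. Elsewhere we integrate by parts in $\tau'$ and use $i=1$. Both parts are $O(\gamma^{3/4-j/2}\alpha)$ in $\|\cdot\|_j$.
\end{proof}

\end{document}
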